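\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hW}{\hat W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{RIGIDITY OF NONNEGATIVELY CURVED MINIMAL SUBMANIFOLDS OF LOW CODIMENSION IN SPHERES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the best constant in Yau's sectional curvature pinching theorem, in each codimension, for all but finitely many dimensions: it is zero. More precisely, for every $p$ there is $N(p)$ such that a compact minimal submanifold $M^n$ of $S^{n+p}(1)$ with $K_M\ge0$ and $n>N(p)$ is a product of round spheres and a factor of dimension at most $N(p)$. In particular, $M$ is totally geodesic if $K_M>0$. Nothing is assumed about the normal bundle. We deduce a rigidity theorem for submanifolds with parallel mean curvature. We also give a counterexample to the conjecture of Gu and Xu on the mean curvature flow.
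\end{abstract}

\section{Introduction}

A basic question about minimal submanifolds of spheres, going back to Simons \cite{Simons}, is which curvature bounds force them to be standard. Throughout, submanifolds are connected, immersed and without boundary, and $K_M$ and $H$ denote the sectional curvature and the normalized mean curvature. For the sectional curvature, the fundamental result is due to Yau \cite{Yau}.

\medskip\noindent\textbf{Theorem A.} \emph{An oriented compact minimal submanifold $M^n$ of $S^{n+p}(1)$ with $K_M\ge\frac{p-1}{2p-1}$ is totally geodesic, a standard product of two spheres, or the Veronese surface.}

\medskip
Itoh \cite{Itoh} proved a rigidity theorem with the constant $\frac n{2(n+1)}$. Gu and Xu \cite{GuXu} replaced Yau's constant by $\frac p{2(p+1)}$ for $p\ge2$, and asked for the best pinching constants for the sectional, Ricci and scalar curvatures. The scalar curvature problem was recently solved by Ge, Jia and Li \cite{GJL}; see \cite{LeiXu, LiuYang} for related developments. The sectional curvature problem can be put as follows.

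\medskip\noindent\textbf{Open Problem B.} \emph{Find the least number $\kappa(n,p)$ such that every compact minimal submanifold $M^n$ of $S^{n+p}(1)$ with $K_M>\kappa(n,p)$ is totally geodesic.}

\medskip
Products of spheres show that $\kappa(n,p)\ge0$. For $p\ge2$ the three constants above are all at least $1/3$. The classical rigidity theorems that assume only $K_M\ge0$ require $p=1$ \cite{Nomizu} or a flat normal bundle \cite{Erbacher, Yano}. We show that no such condition is needed when the dimension is large compared with the codimension.

\medskip\noindent\textbf{Theorem 1.} \emph{For every $p\ge1$ there is an integer $N(p)$ with the following property. Let $M^n$ be a compact minimal submanifold of $S^{n+p}(1)$ with $n>N(p)$ and $K_M\ge0$. Then $M$ is a product, with the product immersion,
$$M=S^{n_1}\big(\sqrt{n_1/n}\big)\times\cdots\times S^{n_s}\big(\sqrt{n_s/n}\big)\times M_0^k,\qquad k\le N(p),$$
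where $M_0$ is a point or a compact minimal submanifold of a sphere of radius $\sqrt{k/n}$. In particular, if $K_M>0$ at one point, then $M$ is totally geodesic. Hence
$$\kappa(n,p)=0\qquad\text{for all } n>N(p).$$}

\noindent\textbf{Remark 1.} A condition on the dimension is necessary. The standard minimal embeddings of the four projective planes have $K_M\ge1/3$ and $n=2p-2$, with $p=2,3,5,9$. The factor $M_0$ is also necessary, since any nonnegatively curved example has a minimal product with a sphere of any dimension. Our proof is by contradiction and gives no numerical value for $N(p)$.

\medskip
Let $F^{n+p}(c)$ be the simply connected space form of curvature $c$. The next result replaces the pinching constant in \cite[Theorem 2]{GuXu} by zero in large dimensions. For $c=0$ it is a version of Liebmann's theorem in higher codimension.

\medskip\noindent\textbf{Theorem 2.} \emph{Let $M^n$, $n>N(p)$, be a compact submanifold of $F^{n+p}(c)$ with nonzero parallel mean curvature and $c+H^2>0$. If $K_M\ge0$ everywhere and $K_M>0$ at one point, then $M$ is a totally umbilical sphere $S^n(1/\sqrt{c+H^2})$.}

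\medskip
Gu and Xu \cite{GuXu} also conjectured a parabolic version of their theorem. For $c=0$ and $p\ge n$ it asserts that the mean curvature flow contracts every compact submanifold with $K_M>\frac n{2(n+1)}H^2$ to a round point. This is false, and no constant less than $1$ works in all dimensions.

\medskip\noindent\textbf{Theorem 3.} \emph{For every $n\ge2$ there is an immersed $n$-sphere in $\mathbf R^{2n+1}$ with
$$K_M\ge\frac{n^2}{(n+1)^2+1}H^2>\frac n{2(n+1)}H^2$$
whose mean curvature flow does not converge to a round point.}

\medskip
The difficulty in Theorem 1 is the normal curvature term in Simons' formula, which has the wrong sign. We apply the maximum principle to partial traces of the second fundamental form over a nested family of subspaces. At a maximizing family, the normal curvature term essentially comes from a subspace of bounded dimension. Exchanging a few vectors then shows that it is at most $9/10$ of the favourable term. Maximizing over tangent directions is a method of Ros \cite{Ros} and Gauchman \cite{Gauchman}, who worked on the unit tangent bundle. We also use a discrete form of Cheeger's level set argument \cite{Cheeger}.

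\section{Notation and lemmas}

Let $\psi:M^n\to S^{n+p}(1)\subset\mathbf R^{n+d}$, $d=p+1$, be a minimal immersion with $K_M\ge0$. Let $\sigma$ be $n^{-1/2}$ times its second fundamental form \emph{in $\mathbf R^{n+d}$}. For a normal vector $\eta$ define $A_\eta$ by $\ip{A_\eta v}w=\ip{\sigma(v,w)}\eta$. Let $A_1,\dots,A_d$ correspond to an orthonormal normal frame.

For operators on $T_xM$, we write $\ip\cdot\cdot$ and $|\cdot|$ for the Hilbert--Schmidt product and norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_1$ for the trace norm. The norm $\|\cdot\|_{(t)}$ is the Euclidean length of the vector of the $t$ largest singular values. We identify a subspace with the orthogonal projection onto it, and a unit vector with the line it spans. For symmetric $B,C$ put
$$\sigma(B)=\sum_i\sigma(Be_i,e_i),\qquad \Phi B=A_{\sigma(B)},\qquad G\eta=\sigma(A_\eta),$$
$$\Phi(B,C)=\ip{\Phi B}C=\ip{\sigma(B)}{\sigma(C)}.$$
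Minimality gives $\Phi I=I$. The Gauss equation and $K_M\ge0$ give
\begin{equation}\label{gauss}
|\sigma(v,w)|^2\le\Phi(v,w),\qquad \sum_\alpha|PA_\alpha Q|^2\le\Phi(P,Q)
\end{equation}
for all unit vectors $v,w$ and subspaces $P,Q$. Thus $\Phi$ preserves traces and positive semidefiniteness, and $\|\Phi B\|_1\le\|B\|_1$. Set
$$D(B)=\ip B{(1-\Phi)B},\qquad Y(B,C)=\sum_\alpha\ip{[A_\alpha,B]}{[A_\alpha,C]},\qquad Y(B)=Y(B,B).$$
If $Be_i=b_ie_i$ in an orthonormal basis, then
\begin{equation}\label{dir}
D(B)=\frac12\sum_{i,j}(b_i-b_j)^2\Phi(e_i,e_j),\qquad Y(B)=\sum_{i,j}(b_i-b_j)^2|\sigma(e_i,e_j)|^2.
\end{equation}
In particular $D\ge0$, so the eigenvalues of $\Phi$ and $G$ lie in $[0,1]$. We use the following consequences freely.
\begin{itemize}
\item $|\sigma(B)|\le|B|$, $|A_\eta|\le|\eta|$, and $|B-\Phi B|^2\le D(B)\le|B|^2$.
\item $Y(B)\le2D(B)$, and $Y(B)\le d$ if $0\le B\le I$.
\item $D(\varphi(B))\le D(B)$ for every $1$-Lipschitz function $\varphi$.
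\item $D(P)=\Phi(P,P^\perp)$ for a projection $P$, and $D(PQ)\le D(P)+D(Q)$ for commuting projections.
\end{itemize}
Finally, put
$$g(B)=\ip{\sigma(B)}{(1-G)\sigma(B)}=\ip B{\Phi(1-\Phi)B},\qquad b(B)=Y(B,\Phi B).$$
The quadratic form $g$ is nonnegative, and
\begin{equation}\label{gb}
D(\Phi B)\le g(B)=D(B)-|B-\Phi B|^2,\qquad b(B)^2\le2Y(B)g(B).
\end{equation}

\noindent\textbf{Lemma 1.} \emph{Extend a symmetric operator $B$ on $T_xM$ by parallel transport along the geodesics from $x$. Then, at $x$,}
$$\tfrac12\Delta|\sigma(B)|^2\ge n\big(g(B)-b(B)\big).$$

\noindent\textbf{Proof.} In our normalization Simons' identity \cite{Simons} reads
$$(\Delta\sigma)_\alpha=n\Big(A_\alpha-\Phi A_\alpha-\sum_\gamma[A_\gamma,[A_\gamma,A_\alpha]]\Big).$$
In the direction of the position vector both sides vanish. Since $\nabla B=0$ and $\Delta B=0$ at $x$, we obtain $\frac12\Delta|\sigma(B)|^2=|\nabla\sigma(B)|^2+n(g(B)-b(B))$. \hfill$\square$

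\medskip\noindent\textbf{Lemma 2.} \emph{Given a subspace $W$ and a number $k>0$, there is a subspace $U\subset W$ with $\dim U\le k$ such that, for every subspace $Q$ and every $\eta$,}
$$|QA_\eta(W-U)|^2\le\frac{d^2}k|\eta|^2\,\Phi(Q,W).$$

\noindent\textbf{Proof.} The operators $WA_\zeta W$ form a space of dimension at most $d$. By Auerbach's lemma it has a basis $B_i$ with $\|B_i\|_1=1$ in which the coefficients of each element $B$ are at most $\|B\|_1$ in absolute value. Let $U$ be spanned by the eigenvectors of the $B_i$ whose eigenvalues exceed $d/k$ in absolute value. Then $\dim U\le k$.

For a unit vector $v$, the operator $W(\Phi v)W\ge0$ has trace $\Phi(v,W)$. Hence $\Phi(v,w)\le\frac{d^2}k\Phi(v,W)$ for every unit $w\in W-U$. Apply this and (\ref{gauss}) to the pairs of singular vectors of $QA_\eta(W-U)$, and sum. \hfill$\square$

\medskip\noindent\textbf{Lemma 3.} \emph{Let $f_0,\dots,f_l\ge0$ have sum $I$, and let $P_0$ be a projection. Put $\epsilon_0=|P_0-f_0|$ and $\epsilon_j=|f_j-f_j^2|$ for $j\ge1$. There is an orthogonal decomposition $I=P_0+\dots+P_l$ with $|P_j-f_j|\le C(l)(\epsilon_0+\dots+\epsilon_j)$.}

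\medskip\noindent\textbf{Proof.} The spectral projection of a symmetric operator for $(\frac12,\infty)$ is a projection nearest to it. Call this its rounding. Suppose $Q=P_0+\dots+P_{j-1}$ has been constructed, with $j<l$. The rounding $P$ of $f_j$ satisfies $|P-f_j|\le2\epsilon_j$. Hence $Q+P\le I+R$ with $|R|\le C(l)(\epsilon_0+\dots+\epsilon_j)$. The eigenvalues of $Q+P$ above $1$ are the numbers $1+s$, where $s$ is a nonzero singular value of $QP$. Monotonicity of eigenvalues gives $|QP|\le|R|$. We may therefore take $P_j$ to be the rounding of $Q^\perp PQ^\perp$. Finally put $P_l=I-P_0-\dots-P_{l-1}$. \hfill$\square$

\section{Proof of the theorems}

Fix $p$, and consider any sequence of compact minimal submanifolds $M^n\subset S^{n+p}(1)$ with $K_M\ge0$ and $n\to\infty$. We suppress the index of the sequence. We write $u\lesssim v$ if $u\le Cv$ for large $n$, with $C$ independent of $n$. We write $u=o(v)$ if $|u|\le\epsilon_nv$ with $\epsilon_n\to0$.

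An \emph{almost splitting of length $l$} is a choice, along a subsequence, of points $x\in M$ and orthogonal decompositions $T_xM=W_1\oplus\dots\oplus W_l$ such that
$$n_a:=\dim W_a\to\infty,\qquad D(W_a)=o(n_a).$$
Length $1$ always occurs. The normal vectors $\sigma(W_a)/\sqrt{n_a}$ are asymptotically orthonormal, so $l\le d$. From now on $l$ is the \emph{largest} length that occurs.

\medskip\noindent\textbf{Lemma 4.} \emph{Let $(W_a)$ be any almost splitting of length $l$. There is no subsequence with symmetric operators $B$ satisfying}
$$|B|=1,\qquad\|B\|\to0,\qquad D(B)\to0,\qquad\ip B{W_a}=o(\sqrt{n_a})\quad(1\le a\le l).$$

\noindent\textbf{Proof.} Write $W_J=\sum_{a\in J}W_a$. We first claim that projections $Q$ with $m=\dim Q\to\infty$ and $D(Q)=o(m)$ satisfy
\begin{equation}\label{claim}
\min_J|Q-W_J|^2=o(m).
\end{equation}
We may assume that each $n_a/m$ has a limit in $[0,\infty]$. Call $a$ small if the limit is finite, and let $L$ be the sum of the remaining $W_a$.

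Let $a$ be small. Then $\Phi W_a=A_\eta$ with $|\eta|^2=O(m)$, $\|A_\eta\|\le1$ and $|W_a-A_\eta|^2=o(m)$. Lemma 2 with $W=Q^\perp$ and $k=\epsilon m$ gives $|QA_\eta Q^\perp|^2\le\epsilon m+O(D(Q)/\epsilon)$ for each $\epsilon>0$. Hence $|[Q,W_a]|^2=o(m)$. Rounding the block diagonal part of $Q$, we get a projection
$$Q'=Q_\infty+\sum_{a\text{ small}}Q_a,\qquad Q_\infty\subset L,\quad Q_a\subset W_a,\quad|Q-Q'|^2=o(m).$$
Then $D(Q')=o(m)$, so $D(Q_a)$, $D(W_a-Q_a)$ and $D(Q_\infty)$ are all $o(m)$.

By maximality of $l$ we have $\min(\dim Q_a,n_a-\dim Q_a)=o(m)$, since otherwise $W_a$ could be split. Also $\dim Q_\infty=o(m)$. Otherwise we could take $Q_\infty$ as a new part, replace each $W_a\subset L$ by $W_a\cap Q_\infty^\perp$, and add what is left of $L$ to one of these. This changes each such $W_a$ by an operator of rank $O(m)=o(n_a)$, and gives an almost splitting of length $l+1$. This proves (\ref{claim}).

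Now suppose that $B$ exists. We may assume that its positive part satisfies $|B_+|^2\ge\frac12$. For $s>0$ let $Q_s$ be the spectral projection of $B$ for $(\sqrt s,\infty)$. The measure $\mu=\dim Q_s\,ds$ has mass $|B_+|^2$ and is supported in $[0,\|B\|^2]$. By (\ref{dir}) and the Cauchy--Schwarz inequality,
$$\int_0^\infty D(Q_s)\,ds=\frac12\sum_{i,j}\big|(b_i)_+^2-(b_j)_+^2\big|\,\Phi(e_i,e_j)\le\sqrt{2D(B)}\to0.$$
Outside a set of $\mu$-mass $o(1)$, we therefore have $\dim Q_s\to\infty$ and $D(Q_s)=o(\dim Q_s)$ uniformly. By (\ref{claim}), there is one $J$ such that $|Q_s-W_J|^2=o(m)$, $m=\dim W_J$, on a set of levels of $\mu$-mass at least $2^{-l-2}$. This set contains a level $s\gtrsim1/m$. Hence
$$\ip B{W_J}\ge\sqrt s\,\dim Q_s-|Q_s-W_J|\gtrsim\sqrt m,$$
a contradiction. \hfill$\square$

\medskip
Pass to a subsequence carrying an almost splitting $(W_a^0)$ of length $l$, and put $m_a=\dim W_a^0$. Choose integers $t\to\infty$ so slowly that
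$$c_a:=t^3/m_a\to0,\qquad c_aD(W_a^0)\to0.$$
Put $\omega_1=1$ and $\omega_a=\frac34$ for $a\ge2$. A \emph{configuration} at $x\in M$ is an orthogonal decomposition $T_xM=W_1\oplus\dots\oplus W_l$, together with $t$-dimensional subspaces $T_a\subset W_a$. We set $Z=\sum\omega_aT_a$ and
$$E=|\sigma(Z)|^2-\sum_ac_a\Big(D(W_a)+\frac12|\dim W_a-m_a|\Big),$$
$$\Gamma=g(Z)+\sum_ac_ag(W_a),\qquad\beta=b(Z)+\sum_ac_ab(W_a).$$
Since $D(W_a)=\dim W_a-|\sigma(W_a)|^2$, Lemma 1 shows that the parallel extension of a configuration satisfies
\begin{equation}\label{lap}
\tfrac12\Delta E\ge n(\Gamma-\beta)\quad\text{at }x.
\end{equation}

\noindent\textbf{Lemma 5.} \emph{The following holds for all large $n$ in the sequence. Suppose a configuration maximizes $E$ among the configurations at $x$, and that $E\ge-1$ and $\beta\ge\frac9{10}\Gamma$. Then $\Gamma=\beta=0$. Moreover, there are a subspace $W\subset T_xM$ of dimension $r\ge2$ and a normal vector $z$ such that}
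\begin{equation}\label{umb}
\sigma(v,\cdot)=\ip v\cdot z\quad(v\in W),\qquad A_z=W/r.
\end{equation}

\noindent\textbf{Proof.} It suffices to take such configurations along an arbitrary subsequence and to prove the conclusion for large $n$. Since $|\sigma(Z)|^2\le lt$, we have
\begin{equation}\label{apriori}
\sum_ac_a\Big(D(W_a)+\frac12|\dim W_a-m_a|\Big)\le lt+1.
\end{equation}
Thus $\dim W_a/m_a\to1$, and $(W_a)$ is an almost splitting of length $l$. Put $F=\Phi Z$. Then $0\le F\le I$, $D(F)\le\Gamma$, and $\tr F\le lt=o(\sqrt{m_a})$.

\medskip\noindent\emph{Step 1. Concentration on a subspace of bounded dimension.}
Each of $|b(Z)|$, $|b(W_a)|$ is at most $d$, so $\Gamma=O(1)$. Then $|F|=O(1)$, for otherwise $F/|F|$ contradicts Lemma 4. Hence each $T_a$ contains a unit vector $v_a$ with $\ip F{v_a}\le|F|/\sqrt t\to0$. Note that
\begin{equation}\label{self}
\ip Fv\ge\omega_a|\sigma(v)|^2\quad\text{for unit }v\in T_a.
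\end{equation}

Let $w\in W_a-T_a$ be a unit vector. Replacing $v_a$ by $w$ in $T_a$ cannot increase $E$, so $\omega_a|\sigma(w)-\sigma(v_a)|^2\le2\ip F{v_a}$. Thus $|\sigma(w)|\to0$.

Next let $w\in T_a$ be a unit vector, $a\ge2$. Exchange $w$ and $v_1$, both between $T_a,T_1$ and between $W_a,W_1$. By convexity of $|\sigma(\cdot)|^2$, this changes $E$ by at least $\frac12(\ip Fw-\ip F{v_1})-2(c_1+c_a)$. So $\ip Fw\to0$, and again $|\sigma(w)|\to0$.

These limits are uniform in $w$. Since $|\sigma(u,w)|^2\le|\sigma(w)|$ for unit $u$, we obtain $\|A_\alpha T_1^\perp\|\to0$. Hence $\|[A_\alpha,Z]\|\to0$, while $\|[A_\alpha,F]\|_1\le2|F|=O(1)$. It follows that $b(Z)\to0$, and so $\Gamma\to0$.

We have $F=A_{\sigma(Z)}$ with $|\sigma(Z)|^2=g(Z)+|F|^2=O(1)$. Choose positive $\lambda\to0$ with $\|FT_1^\perp\|\le\lambda^2$. Since $D(\min(F,\lambda))\le\Gamma\to0$, Lemma 4 gives $|\min(F,\lambda)|\to0$. The operator $(F-\lambda)_+$ has rank $O(\lambda^{-2})$, so $|(F-\lambda)_+T_1^\perp|^2=O(\lambda^2)$. Therefore $F_1=T_1FT_1$ satisfies $|F-F_1|\to0$, and
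$$g(Z)=\ip FZ-|F|^2=\tr(F_1-F_1^2)+\ip F{Z-T_1}+o(1).$$
The two terms on the right are nonnegative, so both tend to zero.

Let $V\subset T_1$ be the rounding of $F_1$; it may be zero. Then $\|F_1-V\|_1\to0$, $|F-V|\to0$ and $\dim V=O(1)$. Using (\ref{self}) on $T_1-V$, and $|\sigma(Z-V)|^2\le\ip F{Z-V}$, we get
\begin{equation}\label{loc}
\delta:=D(V)\to0,\qquad\|A_\alpha V^\perp\|\to0,\qquad|\sigma(Z-V)|\to0.
\end{equation}
Put $\hW_a=W_a\cap V^\perp$, $\hat T_a=T_a\cap V^\perp$ and $t_a=\dim\hat T_a=t-O(1)$. Uniformly for symmetric $B$,
\begin{equation}\label{poinc}
|B|^2\lesssim D(B)+|BV|^2+\sum_a\ip B{\hW_a}^2/m_a.
\end{equation}
Indeed, suppose $|B|=1$ and the right side tends to zero along a subsequence. Then $|B-A_{\sigma(B)}|\to0$, so (\ref{loc}) gives $\|B\|\to0$. This contradicts Lemma 4.

\medskip\noindent\emph{Step 2. A lower bound for $g(Z)$.}
Write
$$Z=V+\Theta+X,\qquad\Theta=\sum_a\theta_a\hW_a,\qquad\theta_a=\omega_at_a/\dim\hW_a.$$
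Then $X$ is a sum of traceless operators on the $\hW_a$, with $\|X\|\le1$ and $|X|^2\le lt$. Set
$$y=\sigma(X),\qquad\rho=\sum_a\frac t{m_a}D(\hW_a),\qquad\Lambda=\delta+|y|^2+\rho,\qquad\Omega=\Lambda+\sum_ac_aD(W_a).$$
We have $D(\hW_a)\le D(W_a)+\delta$ and $|\Theta|\to0$. Hence (\ref{apriori}) and (\ref{loc}) give
$$\rho=o(\Omega),\qquad\Lambda\to0,\qquad\Omega=O(t).$$
If $B=V^\perp BV^\perp$ and $\|B\|\le1$, positivity gives $\|V(\Phi B)V\|_1\le\delta$. With (\ref{gauss}), this yields
\begin{equation}\label{rows}
|V(\Phi B)|\le\delta+|\sigma(B)|\sqrt\delta.
\end{equation}

Rotating the whole configuration gives the critical point equation
$$[F,Z]+\sum_ac_a[\Phi W_a,W_a]=0.$$
The operator $V[\Phi W_a,W_a]$ equals $V(\Phi P)P$, where $P=W_a$ if $a\ge2$ and $P=W_1^\perp$ if $a=1$. Its squared norm is at most $\Phi(V,P)\le\delta$. Hence $|VF(I-Z)|=o(\sqrt\delta)$. Also $VF(T_1-V)=0$ and $I-Z\ge\frac14T_1^\perp$, so $|VFV^\perp|=o(\sqrt\delta)$. By (\ref{gauss}) and (\ref{loc}), the same bound holds for
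$$V(\Phi V)V^\perp=VFV^\perp-VA_{\sigma(Z-V)}V^\perp.$$
The two diagonal blocks of $V-\Phi V$ are semidefinite with traces $\pm\delta$. Thus
\begin{equation}\label{vfix}
|V-\Phi V|^2=o(\delta).
\end{equation}

By (\ref{gb}), $g(V)=\delta-o(\delta)$. The cross term in $g(V+X)$ is $2\ip{V-\Phi V}{\Phi X}=o(\Lambda)$. Moreover $g(\Theta)\le D(\Theta)=o(\rho)$. Therefore
\begin{equation}\label{gz}
g(Z)=\delta+g(X)+o(\Lambda).
\end{equation}

Now apply (\ref{poinc}) to $\Phi X$. We have $D(\Phi X)\le g(X)$, and $|V(\Phi X)|^2=o(\Lambda)$ by (\ref{rows}). Also
$$\ip{\Phi X}{\hW_a}^2=\ip X{\Phi\hW_a-\hW_a}^2\le lt\,D(\hW_a).$$
Hence $|y|^2=g(X)+|\Phi X|^2\lesssim g(X)+\rho+o(\Lambda)$. Together with (\ref{gz}), this proves
\begin{equation}\label{lam}
\Lambda\lesssim\Gamma+o(\Omega).
\end{equation}

\noindent\emph{Step 3. Almost umbilicity on $V^\perp$.}
Call $Z'=V+\sum\omega_aT_a'$ \emph{admissible} if $0\le T_a'\le\hW_a$ and $\tr T_a'=t_a$. Such a $T_a'$ is a convex combination of projections of rank $t_a$ in $\hW_a$. Maximality therefore gives $|\sigma(Z')|\le|\sigma(Z)|$. For $X'=Z'-V-\Theta$ we have
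\begin{equation}\label{lin}
|\Phi(V,X')|\le\delta,\qquad|\Phi(\Theta,X')|=\Big|\sum_a\theta_a\ip{\Phi\hW_a-\hW_a}{X'}\Big|\lesssim\rho.
\end{equation}
The second bound holds because $X'$ commutes with $\hW_a$, $\|X'\|\le1$, and the two diagonal blocks of $\Phi\hW_a-\hW_a$ have trace norm $D(\hW_a)$. Expanding $|\sigma(Z')|^2\le|\sigma(Z)|^2$, we find
\begin{equation}\label{diam}
|\sigma(X')|^2\lesssim\Lambda.
\end{equation}

Put $z_a=\sigma(\hW_a)/\dim\hW_a$. Let $U\subset\hW_a$ have dimension $j\le t_a$. Take $T_a'=U+\tau(\hW_a-U)$, with $\tau=o(1)$ fixed by the trace, and take the other $T_e'$ to be multiples of $\hW_e$. Then (\ref{diam}) gives $|\sigma(U)-jz_a|^2\lesssim\Lambda$. So for orthonormal $v_1,\dots,v_t\in\hW_a$, every sum $\sum\pm(\sigma(v_i)-z_a)$ is $O(\sqrt\Lambda)$. Averaging over the signs,
\begin{equation}\label{diag}
\sum_{i=1}^t|\sigma(v_i)-z_a|^2\lesssim\Lambda.
\end{equation}
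If $w_1,\dots,w_t\in\hW_e$ are orthonormal and $e\ne a$, it follows that
\begin{equation}\label{off}
\sum_i\Phi(v_i,w_i)\le\sum_i\ip{\sigma(v_i)-z_a}{\sigma(w_i)-z_e}+\frac{\Phi(\hW_a,\hW_e)}{\dim\hW_a}+\frac{\Phi(\hW_a,\hW_e)}{\dim\hW_e}\lesssim\Lambda.
\end{equation}
Define $\tilde A_\eta=V^\perp A_\eta V^\perp-\sum_a\ip\eta{z_a}\hW_a$. Use (\ref{diag}) on the eigenvectors of its diagonal blocks, and (\ref{gauss}), (\ref{off}) on the singular vectors of its other blocks. This gives
\begin{equation}\label{kyfan}
\|\tilde A_\eta\|_{(t)}^2\lesssim\Lambda|\eta|^2.
\end{equation}

For $e\ne a$, apply Lemma 2 to $\hW_e$ with $k=t$, and use (\ref{kyfan}) on the exceptional subspace. We get $|\hW_aA_\alpha\hW_e|^2\lesssim\Lambda+D(W_a)/t$. The blocks between $V$ and $V^\perp$ contribute $O(\delta)$, so $Y(W_a)\lesssim\Lambda+D(W_a)/t$. Thus $c_aY(W_a)=o(\Omega)$, and (\ref{gb}) yields
\begin{equation}\label{coarse}
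c_ab(W_a)=o(\Omega).
\end{equation}

\noindent\emph{Step 4. An upper bound for $b(Z)$.}
The operator $Z-V$ has rank at most $lt$ and commutes with every $\hW_a$. So (\ref{gauss}) and (\ref{kyfan}) give $Y(Z-V)\lesssim\Lambda$. As $Y(V)\le2\delta$, we have $Y(Z)\lesssim\Lambda$.

Write $F-V=(\Phi V-V)+\Phi\Theta+\Phi X$. The form $Y$ is $o(\Lambda)$ on each summand. For the first use (\ref{vfix}), and for the second use $Y(\Phi\Theta)\le2g(\Theta)$. For the third,
$$|A_\alpha(\Phi X)|\le\|A_\alpha V^\perp\|\,|y|+|V(\Phi X)|=o(\sqrt\Lambda).$$
Therefore $b(Z)=Y(Z,V)+o(\Lambda)$.

Let $U_a\subset W_a-T_a$ be spanned by the ranges of the operators $(W_a-T_a)A_\alpha V$. Then $k_a=\dim U_a\le d\dim V=O(1)$. Put $\delta_1=\sum_a\Phi(V,U_a)\le\delta$. By (\ref{gauss}),
$$Y(Z,V)=2\sum_{a,\alpha}|VA_\alpha U_a|^2+\frac12\sum_{a\ge2}\sum_\alpha|VA_\alpha T_a|^2\le2\delta_1+\frac12(\delta-\delta_1).$$
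Thus
\begin{equation}\label{bz}
b(Z)\le\tfrac32\delta_1+\tfrac12\delta+o(\Lambda).
\end{equation}

To bound $\delta_1$, we move $U_a$ into $T_a$. Let
$$B=\sum_a\omega_a\Big(U_a-\frac{k_a}{t_a}\hat T_a\Big),\qquad\zeta=\sigma(B).$$
Then $Z+B$ is admissible, $\|B\|\le1$ and $\|B\|_1=O(1)$. By (\ref{diam}), $|\zeta|^2\lesssim\Lambda$. We claim that
\begin{equation}\label{azeta}
|A_\zeta|^2=o(\Lambda).
\end{equation}
First, $|VA_\zeta|^2=o(\Lambda)$ by (\ref{rows}). Second,
$$\sum_a\ip\zeta{z_a}^2\dim\hW_a=\sum_a\frac{\ip B{\Phi\hW_a-\hW_a}^2}{\dim\hW_a}\lesssim\frac\rho t.$$
Third, $\|\tilde A_\zeta\|_{(t)}\lesssim\Lambda$ by (\ref{kyfan}), so the singular values after the first $t$ are $O(\Lambda/\sqrt t)$. Since $\|\tilde A_\zeta\|_1\le2\|\Phi B\|_1=O(1)$, we get $|\tilde A_\zeta|^2\lesssim\Lambda^2+\Lambda/\sqrt t$. This proves (\ref{azeta}).

Consequently $\ip{Gy}\zeta=\ip{A_y}{A_\zeta}=o(\Lambda)$. Also $\Phi(\Theta,B)=O(\rho)$ by (\ref{lin}), and $\Phi(V,B)\ge\frac34\delta_1-o(\delta)$. Maximality now gives
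$$0\ge2\ip{\sigma(Z)}\zeta+|\zeta|^2\ge\tfrac32\delta_1+2\ip{(1-G)y}\zeta+|\zeta|^2-o(\Omega).$$
Completing the square,
$$\tfrac32\delta_1\le|(1-G)y|^2+o(\Omega)\le g(X)+o(\Omega).$$
In (\ref{bz}), use this bound with weight $\frac45$ and the bound $\delta_1\le\delta$ with weight $\frac15$. We obtain $b(Z)\le\frac45(g(X)+\delta)+o(\Omega)$. By (\ref{gz}) and (\ref{coarse}),
\begin{equation}\label{main}
\beta\le\tfrac45\Gamma+o(\Omega).
\end{equation}

\noindent\emph{Step 5. The estimate $\Omega\lesssim\Gamma$.}
Let $f_a=\Phi\hW_a$ and $\phi_a=f_a-f_a^2$. Since $s-s^2$ is $1$-Lipschitz on $[0,1]$,
$$D(\phi_a)\le g(\hW_a)\le2g(W_a)+2\delta.$$
From $0\le\phi_a\le f_a$ and $\phi_a\le I-f_a$ we get
$$|\phi_aV|^2\le\delta,\qquad0\le\ip{\phi_a}{\hW_e}\le\min\big(D(\hW_a),D(\hW_e)\big)\quad\text{for all }e.$$
As $D(\hW_e)=o(m_e)$, inequality (\ref{poinc}) gives $|\phi_a|^2\lesssim g(W_a)+\delta+o(D(W_a))$. Thus $\sum c_a|\phi_a|^2\lesssim\Gamma+o(\Omega)$.

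Apply Lemma 3 with $P_0=V$, $f_0=\Phi V$, and the $f_a$ listed in order of decreasing $c_a$. We obtain an orthogonal decomposition $V^\perp=\sum P_a$. Put $W_1'=V+P_1$, $W_a'=P_a$ for $a\ge2$, and
$$r_a=|W_a'-\Phi W_a|,\qquad h_a=|W_a'-W_a|.$$
The choice of order ensures that
\begin{equation}\label{ra}
\sum_ac_ar_a^2\lesssim\Gamma+o(\Omega).
\end{equation}
In particular $r_a^2\lesssim m_a/t^2$, and
$$|\dim W_a'-\dim W_a|\le h_a^2\le2r_a^2+2D(W_a)=o(m_a).$$

We compare our configuration with one built on $(W_a')$. By convexity of $|\sigma(\cdot)|^2$,
$$D(W_a')-D(W_a)\le\ip{I-2\Phi W_a}{W_a'-W_a}\le-h_a^2+2r_ah_a.$$
Choose $t_a$-dimensional subspaces of the $P_a$ uniformly at random, and add $V$ to the first. The resulting operator $Z'$ has mean $V+\sum\theta_a'P_a$, where $\theta_a'=\omega_at_a/\dim P_a$. By convexity and positivity, some choice satisfies
$$|\sigma(Z')|^2\ge|\sigma(V)|^2+\sum_a\theta_a'^2\big(\dim P_a-D(P_a)\big).$$
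On the other hand, (\ref{lin}) gives
$$|\sigma(Z)|^2\le|\sigma(V)|^2+\sum_a\theta_a^2\dim\hW_a+O(\Lambda).$$
Note that $D(P_a)\le2D(\hW_a)+2h_a^2$. Maximality of $E$ therefore implies
$$0\ge\sum_ac_a\Big(\frac12h_a^2-2r_ah_a\Big)-C\Lambda-C\sum_a\frac{t^2}{m_a^2}h_a^2.$$
Since $t^2/m_a^2=o(c_a)$, it follows from (\ref{lam}) and (\ref{ra}) that $\sum c_ah_a^2\lesssim\Gamma+o(\Omega)$. By (\ref{gb}), $D(W_a)\le g(W_a)+2h_a^2+2r_a^2$. Adding up, $\Omega\lesssim\Gamma+o(\Omega)$, and so $\Omega\lesssim\Gamma$.

Now (\ref{main}) reads $\frac9{10}\Gamma\le\beta\le(\frac45+o(1))\Gamma$. For large $n$ this forces $\Gamma=\beta=\Omega=0$. Then $VA_\alpha V^\perp=0$, $\tilde A_\alpha=0$ and $\Phi\hW_1=\hW_1$. Thus (\ref{umb}) holds with $W=\hW_1$ and $z=z_1$. \hfill$\square$

\medskip\noindent\textbf{Proof of Theorem 1.} We show that, for $n$ large in terms of $p$, either $M$ is totally geodesic or
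\begin{equation}\label{split}
M=S^r\big(\sqrt{r/n}\big)\times M',\qquad 2\le r<n,
\end{equation}
with the product immersion, where $M'$ is compact and minimal of codimension $p-1$ in a sphere of radius $\sqrt{1-r/n}$. The product decomposition then follows by induction on $p$, taking $N(p)$ positive and nondecreasing. In codimension zero, $M'$ is a round sphere or a cover of a circle. The last assertions follow because a nontrivial product has a plane of zero curvature at every point.

Suppose there are counterexamples with $n\to\infty$, and apply the preceding construction to them. Fix a large $n$. Let $\mathcal E(x)$ be the maximum of $E$ over the configurations at $x$. This function is continuous, and the decomposition $(W_a^0)$ shows that $\max\mathcal E>-1$.

Wherever $\mathcal E>-1$, Lemma 5 shows that a maximizing configuration has $\Gamma\ge\beta$. By (\ref{lap}), its parallel extension gives a smooth lower support function for $\mathcal E$ with nonnegative Laplacian at that point. By Calabi's strong maximum principle \cite{Calabi}, $\mathcal E$ is constant. Each support function then has a local maximum at its base point, so $\beta\ge\Gamma$. By Lemma 5, a pair $(W,z)$ satisfying (\ref{umb}) exists at every point of $M$.

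We next choose this pair smoothly on an open set. For fixed $r$, the vectors $z$ occurring in (\ref{umb}) form a compact subset of the normal bundle. They satisfy $|z|^2=1/r$. Distinct ones at the same point have orthogonal subspaces $W$, and hence are orthogonal. Since finitely many closed sets cover $M$, some $r$ occurs at every point of an open set. Take a point $x_0$ of this set at which the number of such $z$ is least. Near $x_0$ these vectors form continuous sections; choose one, $z$. Extend $z(x_0)$ to a smooth normal field $\eta$. Near $x_0$, $W$ is the spectral projection of $A_\eta$ for the eigenvalues close to $1/r$. Hence $W$ and $z=\sigma(W)/r$ are smooth there.

For a section $v$ of $W$, differentiation of (\ref{umb}) gives
$$(\nabla_u\sigma)(v,\cdot)=\ip v\cdot\nabla_u^\perp z+\ip{\nabla_uv}\cdot z-\sigma(\nabla_uv,\cdot).$$
Let $v'\in W$ and $w\in W^\perp$. The Codazzi equation gives
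$$\ip v{v'}\nabla_w^\perp z=\ip{\nabla_{v'}v}wz-\sigma(\nabla_{v'}v,w).$$
Pairing with $z$ shows that $\nabla_{v'}v\in W$. The right side therefore vanishes, and $\nabla_w^\perp z=0$. For a unit $v'\perp v$ we also have
$$\nabla_v^\perp z=(\nabla_v\sigma)(v',v')=(\nabla_{v'}\sigma)(v,v')=0.$$
So $z$ is parallel, and $\nabla W=r\ip{\nabla\sigma}z$ is a totally symmetric $3$-tensor. The derivative of a projection has zero diagonal blocks. Among three vectors from $W\cup W^\perp$, two lie in the same subspace. Hence $\nabla W=0$.

It follows that $W\oplus\mathbf Rz$ is a constant subspace of $\mathbf R^{n+d}$ near $x_0$. Let $\Pi$ be the orthogonal projection onto it. Near $x_0$, $\Pi$ preserves the tangent spaces and induces a parallel projection of rank $r$ on them. Also $|\Pi\psi|^2=r/n$, because $\ip\psi z=-1/\sqrt n$. Minimal immersions into spheres are real analytic, so these identities hold on all of $M$.

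Thus $\Pi\psi:M\to S^r(\sqrt{r/n})$ is a Riemannian submersion with parallel horizontal distribution. Since $S^r$ is simply connected, $M$ is the Riemannian product of $S^r(\sqrt{r/n})$ and a fibre $M'$. If $r=n$, then $M$ is totally geodesic. Otherwise $(1-\Pi)\psi$ immerses $M'$ isometrically with codimension $p-1$ in a sphere of radius $\sqrt{1-r/n}$. This immersion is minimal because $\Delta\psi=-n\psi$. So (\ref{split}) holds, a contradiction. \hfill$\square$

\medskip\noindent\textbf{Proof of Theorem 2.} The shape operator of the mean curvature vector is a Codazzi tensor with constant trace. On a compact manifold whose sectional curvature is nonnegative, and positive at one point, such a tensor is a multiple of the metric \cite[Theorem 16.9]{Besse}. So $M$ is pseudo-umbilical with parallel mean curvature. It is therefore minimal in a totally umbilical hypersurface $S^{n+p-1}(1/\sqrt{c+H^2})$ \cite{Yau}. If $p=1$ we are done. If $p\ge2$, Theorem 1 shows that $M$ is totally geodesic in this sphere. \hfill$\square$

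\medskip\noindent\textbf{Proof of Theorem 3.} Write points of $S^n(1)$ as $(s,u)\in\mathbf R\times\mathbf R^n$, and define
$$\psi_0(s,u)=\big(e^{is}u,\ s^2/2\big)\in\mathbf C^n\times\mathbf R.$$
The first component is a complex extensor in the sense of Chen \cite{Chen}. The induced metric is $|du|^2+(1-s^2)ds^2+s^2ds^2$, so $K_M\equiv1$. Using $\Delta s=-ns$, $\Delta u=-nu$, $|\nabla s|^2=1-s^2$ and $\ip{\nabla s}{\nabla u}=-su$, we find
$$\Delta\psi_0=\Big(-\big(n+1-s^2+i(n+2)s\big)e^{is}u,\ 1-(n+1)s^2\Big).$$
Hence
$$n^2H^2=|\Delta\psi_0|^2=(n+1)^2+1-(2n+1)s^2-s^6.$$
This lies between $n^2$ and $(n+1)^2+1$. Since $n^2>2$, the stated pinching follows.

The map $u\mapsto-u$ corresponds to negation in $\mathbf C^n$, and $s\mapsto-s$ corresponds to complex conjugation. By uniqueness, the mean curvature flow preserves both symmetries. The first keeps the images of the poles $(\pm1,0)$ on the axis $\{0\}\times\mathbf R$. The second then forces these images to coincide. So the solution is never an embedding, and its rescalings cannot converge smoothly to a round sphere. \hfill$\square$

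\medskip
The four projective planes of Remark 1 suggest the sharp dimension in the positively curved case of Theorem 1.

\medskip\noindent\textbf{Conjecture.} \emph{A compact minimal submanifold $M^n$ of $S^{n+p}(1)$ with $K_M>0$ and $n>2p-2$, $n\ge2$, is totally geodesic.}

\medskip
For $p=1$ this follows from Theorem A. For every other $p$, Theorem 1 proves it in all but finitely many dimensions.

\end{document}
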